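\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}
\newtheorem{notation}[equation]{Notation}

\newcommand\CC{\mathbb{C}}
\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\Gm{\mathbb{G}_m}
\newcommand\cO{\mathcal{O}}
\newcommand\cU{\mathcal{U}}
\newcommand\cW{\mathcal{W}}
\newcommand\fp{\mathfrak{p}}
\newcommand\fq{\mathfrak{q}}
\newcommand\fd{\mathfrak{d}}
\newcommand\tL{\widetilde{L}}
\newcommand\tB{\widetilde{B}}
\DeclareMathOperator{\Fuk}{Fuk}
\DeclareMathOperator{\Tw}{Tw}
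\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\val}{val}

\begin{document}

\title{Exact Lagrangians via affine mirrors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{53D12, 53D37, 13F60}

\begin{abstract}
In this note, we classify closed exact Lagrangians in Weinstein manifolds whose mirrors are affine. In the local models of the Gross--Siebert program, every one is homeomorphic to a torus. In a large class of cluster varieties, including all braid varieties, every one with spin universal cover is a rational homotopy torus and defines an open torus chart of the mirror. For acyclic cluster varieties, it is Floer-theoretically equivalent to the torus of a unique cluster. Nothing is assumed about the Maslov class or the fundamental group.
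\end{abstract}

\maketitle

\section{Introduction}

SYZ geometry supplies many affine log Calabi--Yau varieties with a distinguished collection of exact Lagrangian tori. The rank-one local systems on each of them make up an open torus chart of the mirror. The basic examples are the local models
\[
X_{m,n}:=\{z_0\cdots z_m=1+u_1+\cdots+u_n\}\subset\CC^{m+1}\times(\CC^\times)^n,
\]
which have a torus for each chamber of the SYZ base, and affine cluster varieties, which have a torus $L_s$ for each cluster $s$. Gammage \cite{G} studied the former as the first step of a program to understand the symplectic geometry of the latter. Homological mirror symmetry is now known for the local models \cite{G,AS} and for many cluster varieties \cite{HS1,HS2,Hl}. In this paper, we use it to address the converse question: \emph{are there any other closed exact Lagrangians?}

We fix some terminology. An \emph{exact Lagrangian} is always closed, connected and embedded. An affine variety carries its Stein structure and the grading used in mirror symmetry. Two exact Lagrangians are \emph{Floer equivalent} if the objects of the Fukaya category over $\CC$ obtained by equipping them with gradings and rank-one local systems are the same up to isomorphism.

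An extended exchange matrix $\tB$ has \emph{really full rank} if it is injective with torsion-free cokernel. It is \emph{sub-peelable} if its mutable part $B$ is a principal submatrix of a matrix built from the empty one by mutating and by adjoining sinks and sources \cite{HS2}. Acyclic matrices are sub-peelable. Both conditions hold for the braid varieties of any semisimple group, and in particular for open positroid varieties \cite{HS1}.

\begin{theorem}\label{thm:main}
\leavevmode
\begin{enumerate}
\item Let $m,n\geq1$. Every exact Lagrangian in $X_{m,n}$ has vanishing Maslov class and is homeomorphic to the torus $T^{m+n}$. There are at most $n+1$ of them up to Floer equivalence.
\item Let $X$ be the $N$-dimensional upper cluster variety of a sub-peelable matrix $\tB$ of really full rank, and let $Y$ be its mirror. Let $L\subset X$ be an exact Lagrangian whose universal cover $\tL$ is spin. Then $L$ is spin with vanishing Maslov class, $\pi_1(L)\cong\ZZ^N$, and $\tL$ is rationally acyclic. The rank-one local systems on $L$ are mirror to the points of a Zariski open torus $T_L\subset Y$, which determines $L$ up to Floer equivalence.
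\item Suppose in addition that $B$ is skew-symmetric, and either is mutation-equivalent to an acyclic matrix or has a dense $g$-vector fan. Then $L$ is Floer equivalent to $L_s$ for exactly one cluster $s$.
\end{enumerate}
\end{theorem}

\begin{remark}
For the simplest cluster variety, $(\CC^\times)^N=T^*T^N$, the classification is a case of the theorem of Abouzaid and Kragh \cite{Ab1,Kr} on nearby Lagrangians. The idea of reading the topology of $L$ from a fully faithful embedding of its category of local systems comes from \cite{Ab1}. Away from cotangent bundles, the closest results we know are the following. Abouzaid--Smith \cite{AbSm} treat plumbings. Ganatra--Pomerleano \cite{GP} restrict the diffeomorphism types of oriented exact Lagrangians in conic bundles of complex dimension three. Li \cite{Li} uses mirror symmetry to exclude exact tori from certain conic bundles. Dimitroglou Rizell \cite{DR} classifies homologically essential tori in $X_{1,1}$ up to Hamiltonian isotopy.

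Part (2) is weaker than part (1) only because mirror symmetry for cluster varieties is stated in \cite{HS1,HS2} over $\CC$. We do not prove that $L$ is homeomorphic to a torus in that case, and we make no claim about Hamiltonian isotopy.
\end{remark}

The main input to Theorem \ref{thm:main} is a result which uses nothing about the mirror except that it is affine. Let $k$ be an algebraically closed field. We write $\cW(X)$ for the $\ZZ$-graded wrapped Fukaya category over $k$, with trivial background class and with local systems allowed on closed Lagrangians. We write $\Tw\cW(X)$ for its twisted complexes and $\Fuk(X)$ for its perfect modules.

\begin{definition}\label{def:affine}
A graded Weinstein manifold $X$ has \emph{affine mirror $Y=\Spec R$ over $k$} if $R$ is a finitely generated integral $k$-algebra and some $G\in\Tw\cW(X)$ split-generates and satisfies $HW^*(G,G)\cong R$, concentrated in degree zero. In this case $\Fuk(X)\simeq\Perf(Y)$, with $G$ corresponding to $\cO_Y$.
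\end{definition}

\begin{theorem}\label{thm:main2}
Let $X$ be a Weinstein manifold of real dimension $2N$ with affine mirror $Y$ over $k$, and let $L\subset X$ be an exact Lagrangian. If $\operatorname{char}k\neq2$, assume that $\tL$ is spin.
\begin{enumerate}
\item The Maslov class of $L$ vanishes, $\pi_1(L)\cong\ZZ^N$, and $H_i(\tL;k)=0$ for $i>0$. If $\operatorname{char}k\neq2$, then $L$ is spin.
\item There is an open subset $T_L\cong\Gm^N$ of $Y$ such that the objects $(L,E)$, for $E$ a rank-one local system, are up to shift exactly the skyscraper sheaves $k_y$ with $y\in T_L$. A point $y$ lies in $T_L$ if and only if Viterbo restriction to a neighborhood of $L$ does not annihilate $k_y$.
\end{enumerate}
If $X$ has an affine mirror in every characteristic, then every exact Lagrangian in $X$, with no assumption on $\tL$, is homeomorphic to $T^N$.
\end{theorem}

The proof rests on two known theorems. Sylvan \cite{Sy} showed that Viterbo restriction is a localization of module categories, and Neeman \cite{Ne} classified such localizations for a commutative noetherian ring. Together they turn the cotangent fiber of $L$ into a perfect complex on part of $Y$. Its endomorphisms are chains on the loop space of $L$, so it has no self-extensions of positive degree, and this forces it to be a line bundle.

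In \S\ref{sec:charts}, we deduce Theorem \ref{thm:main} from Theorem \ref{thm:main2}, which is proved in \S\ref{sec:loc}. Some consequences and open questions are collected in \S\ref{sec:syz}. We end the introduction with an example.

\begin{example}
The top-dimensional open positroid variety in $\mathrm{Gr}(2,n)$ has cluster type $A_{n-3}$. By Theorem \ref{thm:main}, the Floer equivalence classes of its spin exact Lagrangians are in bijection with the triangulations of an $n$-gon. For $\mathrm{Gr}(3,6)$, $\mathrm{Gr}(3,7)$ and $\mathrm{Gr}(3,8)$ there are exactly $50$, $833$ and $25080$ classes, respectively.
\end{example}

\section{Counting torus charts}\label{sec:charts}

In this section we assume Theorem \ref{thm:main2}. By part (2) of that theorem, $L$ and $L'$ are Floer equivalent if and only if $T_L=T_{L'}$. It therefore remains to recall the relevant mirror theorems and to list the torus charts of the mirrors.

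\begin{notation}
An \emph{open torus} in a variety is a Zariski open subset isomorphic to an algebraic torus. Since it is affine, its complement is a divisor. All varieties in this section are complex unless another field is named.
\end{notation}

We begin with the local models. The following theorem is proved over $\CC$ in \cite{G}. We use the form given by Abouzaid and Sylvan, who work over a commutative coefficient ring.

\begin{theorem}[{\cite[Theorem 1.1]{AS}}]\label{thm:hms-local}
The variety $X_{m,n}$ has affine mirror $X_{n,m}$ over $k$, with $G$ the positive real locus.
\end{theorem}

\begin{lemma}\label{lem:local-charts}
For $m,n\geq1$, the open tori in $X_{n,m}$ are the $n+1$ sets $\{z_j\neq0\text{ for all }j\neq i\}$, where $0\leq i\leq n$.
\end{lemma}

\begin{proof}
These sets are clearly tori. Conversely, let $T$ be an open torus and put $\Sigma=1+u_1+\cdots+u_m$. The $u_j$ are units on $T$, so $u:T\to(\CC^\times)^m$ is a translate of a homomorphism. It is dominant, hence surjective with isomorphic fibers.

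Over a point where $\Sigma\neq0$, the fiber is open in $\{z_0\cdots z_n=\Sigma\}\cong(\CC^\times)^n$. It is therefore connected, and so is an $n$-dimensional torus. It must be all of $(\CC^\times)^n$, because deleting a divisor from a torus increases the rank of its group of units modulo constants. Thus $T\supset\{\Sigma\neq0\}$.

The components of $\{\Sigma=0\}$ are the divisors $\{z_j=0\}$, so $T=\{z_j\neq0\text{ for }j\in J\}$ for some $J\subset\{0,\ldots,n\}$. Over a point where $\Sigma=0$, the fiber of $T$ is $(\CC^\times)^J\times\{\prod_{i\notin J}z_i=0\}$. This is a torus only when $|J|=n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
By Theorem \ref{thm:hms-local}, the last assertion of Theorem \ref{thm:main2} applies. So every exact Lagrangian is homeomorphic to a torus, and in particular has spin universal cover. Now apply Theorem \ref{thm:main2} over $\CC$, together with Lemma \ref{lem:local-charts}.
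\end{proof}

Tori corresponding to all $n+1$ charts are described in \cite[\S1]{AS}, so the bound is attained.

We turn to cluster varieties. Write $\cU(\tB)$ for the spectrum of the upper cluster algebra, with frozen variables inverted. Suppose $\tB$ has $r$ mutable and $f$ frozen indices, and set
\[
\mathcal P:=\cU_{\mathrm{prin}}(-B^{\mathsf T})\times(\CC^\times)^f,
\]
where the subscript denotes principal coefficients. We regard $\mathcal P$ as a cluster variety with $f$ extra frozen variables. The mirror of $\cU(\tB)$ is the quotient $Y=[\mathcal P/H]$ by an action of $H=(\CC^\times)^r$. Its \emph{cluster charts} are the quotients of the cluster tori of $\mathcal P$.

\begin{theorem}[{\cite[Theorem 1.7]{HS2}, \cite[Theorem 1.3]{HS1}}]\label{thm:hms-cluster}
Let $\tB$ be sub-peelable of really full rank. Then $X=\cU(\tB)$ and $Y$ are smooth affine varieties. The variety $X$ has a Liouville structure, symplectomorphic to its Stein structure, in which the positive real locus $L_+$ and the unitary tori $L_s$ of all the seeds are exact Lagrangian submanifolds. There is an equivalence $\Fuk(X)\simeq\Perf(Y)$ over $\CC$ taking $L_+$ to $\cO_Y$. It identifies Viterbo restriction to $L_s$ with restriction to the cluster chart of $s$.
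\end{theorem}

The first assertion, applied to principal coefficients, shows that $\mathcal P$ is also smooth and affine. We record some standard facts about such varieties.

\begin{lemma}\label{lem:divisors}
Let $\mathcal Z$ be a smooth affine upper cluster variety of really full rank, and let $T_0\subset\mathcal Z$ be a cluster torus, with mutable variables $x_1,\ldots,x_r$. The invariant volume form $\Omega$ of $T_0$ extends to a nowhere vanishing form on $\mathcal Z$. The divisors of the $x_i$ are reduced and irreducible, and they are the components of $\mathcal Z\setminus T_0$. Hence $\mathcal Z$ is factorial, and $H^2(\mathcal Z;\ZZ/2)\to H^2(T_0;\ZZ/2)$ is injective.
\end{lemma}

\begin{proof}
By \cite[Corollary 1.9]{BFZ}, the union of $T_0$ and its $r$ mutations has the same regular functions as $\mathcal Z$. Its complement therefore has codimension at least two. Mutation preserves $\Omega$ up to sign, which gives the first claim.

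On this union, $x_i$ vanishes only in the $i$th mutated torus, where it is a unit times the exchange binomial. This binomial is irreducible because the columns of the exchange matrix are primitive. This proves the second claim, and factoriality follows. Finally, the classes of the $x_i$ in $H^1(T_0;\ZZ/2)$ map onto $H^2(\mathcal Z,T_0;\ZZ/2)=(\ZZ/2)^r$, so the last claim follows from the exact sequence of the pair.
\end{proof}

In particular, there is no ambiguity about the background class in Theorem \ref{thm:hms-cluster}. It must vanish on $L_s$, since otherwise $\Fuk(T^*L_s)$ would be the category of modules over a noncommutative torus, and so it vanishes on $X$. Thus $X$ has affine mirror $Y$ over $\CC$, with $G=L_+$.

To list the open tori we use theta functions. Let $\Lambda$ be the character lattice of the initial torus $T_0\subset\mathcal P$. Sub-peelable matrices have reddening sequences \cite[\S2.1]{HS2}, so the following facts are available.
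\begin{enumerate}
\item[(T1)] The ring $\cO(\mathcal P)$ has a basis $\{\vartheta_p\}_{p\in\Lambda}$, in which $\vartheta_p$ has leading monomial $z^p$. Each seed $s$ has a full-dimensional cone $C_s\subset\Lambda_\RR$, whose lattice points index the cluster monomials of $s$ \cite[Theorem 0.3, Proposition 0.14]{GHKK}.
\item[(T2)] The scattering diagram may be taken to consist of rational walls $\fd\subset\nu^\perp$ with functions $(1+z^v)^c$, where $c>0$ and $0\neq v\in\nu^\perp$. The coefficient of $\vartheta_t$ in $\vartheta_p\vartheta_q$ is a sum of positive contributions. There is one for each pair of broken lines with initial exponents $p,q$ which end at a fixed generic point near $t$ and whose final exponents add to $t$ \cite[Theorem 1.13, Proposition 6.4]{GHKK}.
\item[(T3)] Every toric valuation $\val$ of $T_0$ satisfies $\val(\sum c_p\vartheta_p)=\min_{c_p\neq0}\val(\vartheta_p)$ \cite[Theorem 1.1]{CMMM}.
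\item[(T4)] If $B$ is skew-symmetric and acyclic, then every nonempty open subset of $\Lambda_\RR$ which meets no wall meets the interior of some $C_s$.
\end{enumerate}
The last fact combines known results as follows. By \cite[Theorems 1.4, 1.5]{Br}, the wall-crossing at a general point $\theta$ of a hyperplane is given by the Euler characteristics of the moduli spaces of framed $\theta$-semistable representations of the quiver. These spaces are smooth and projective with no odd cohomology \cite{ER}, so the wall-crossing is nontrivial whenever a nonzero semistable representation exists. By \cite{Asai}, the chambers cut out by the existence of semistable representations are the cones of two-term silting complexes. For an acyclic quiver these are all connected by mutations \cite{BMRRT}, so they are the cones $C_s$.

\begin{proposition}\label{prop:cluster-charts}
Let $B$ be skew-symmetric and sub-peelable. If $B$ is acyclic, or if the union of the $C_s$ is dense, then every open torus in $\mathcal P$ is a cluster torus.
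\end{proposition}

\begin{proof}
Let $T\subset\mathcal P$ be an open torus, with a chosen origin, and let $\Gamma$ be the monoid of characters of $T$ which are regular on $\mathcal P$. It is cut out by requiring nonnegative order along each component of $\mathcal P\setminus T$. Since $\mathcal P$ is factorial, some character vanishes along all of these components. So $\Gamma$ is the set of lattice points in a full-dimensional rational cone, and $T=\{\chi\neq0\}$ for every $\chi$ in its interior.

We first show that each $\chi\in\Gamma$ is a multiple of a theta function. The invariant volume form of a torus has at most a simple pole along any divisorial valuation, and has a pole exactly along the toric ones \cite[Lemma 1.8]{GHK}. By Lemma \ref{lem:divisors}, $\Omega|_T$ is a character times an invariant form of $T$. That character is trivial, for otherwise $\Omega$ would have a multiple pole along some toric divisor of $T$. Hence $T$ and $T_0$ have the same toric valuations. Write $\chi=\sum c_p\vartheta_p$. If $c_p\neq0$, then by (T3) the Laurent polynomial $\vartheta_p/\chi$ on $T$ has nonnegative order along every toric divisor, so it is constant. This proves the claim.

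Write $p(\chi)$ for the index of this theta function. Comparing leading monomials shows that $\chi\mapsto p(\chi)$ is additive, and it is injective. Its image is therefore $\Lambda'\cap\sigma$, for a finite-index sublattice $\Lambda'\subset\Lambda$ and a full-dimensional rational cone $\sigma$. We have
\begin{equation}\label{eq:mult}
\vartheta_p\vartheta_q=\vartheta_{p+q}\qquad\text{for all }p,q\in\Lambda'\cap\sigma.
\end{equation}
It now suffices to show that the interior of $\sigma$ meets the interior of some $C_s$. Indeed, for $p\in\Lambda'$ in both interiors, the set $\{\vartheta_p\neq0\}$ is equal both to $T$ and to the cluster torus of $s$.

This is immediate if the $C_s$ are dense. In the acyclic case, by (T4), we need only check that no wall meets the interior of $\sigma$. Suppose that a wall $\fd\subset\nu^\perp$ with function $(1+z^v)^c$ does. Choose $w\in\Lambda'$ in the relative interior of $\fd$ and in the interior of $\sigma$, and choose $e\in\Lambda'$ with $\langle\nu,e\rangle>0$. For $\ell\gg0$, the points $p=\ell w+e$ and $q=\ell w-e$ lie in $\sigma$, and $t=p+q+v$ lies in the relative interior of $\fd$.

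Take a generic point $x$ very close to $t$ with $\langle\nu,x\rangle<0$. The ray $x+\RR_{\geq0}(p+v)$ crosses $\nu^\perp$ near $t$, hence in $\fd$. So there is a broken line ending at $x$ which has initial exponent $p$, bends once at this crossing, and has final exponent $p+v$. Pair it with the straight line of exponent $q$. By (T2), $\vartheta_t$ occurs in $\vartheta_p\vartheta_q$, contradicting \eqref{eq:mult}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(2) and (3)]
Part (2) is Theorem \ref{thm:main2} applied to Theorem \ref{thm:hms-cluster}. For (3), in the mutation-acyclic case we take the initial seed to be acyclic. Since $Y$ is a scheme, $\mathcal P\to Y$ is an $H$-torsor. Its restriction to the torus $T_L$ is trivial, so the preimage of $T_L$ is an open torus in $\mathcal P$. By Proposition \ref{prop:cluster-charts}, $T_L$ is the cluster chart of some seed $s$. By the last sentences of Theorems \ref{thm:hms-cluster} and \ref{thm:main2}(2), this chart is $T_{L_s}$. Thus $L$ is Floer equivalent to $L_s$.

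For uniqueness, a cluster torus of $\mathcal P$ determines its mutable variables up to units, by Lemma \ref{lem:divisors}. It therefore determines the cone $C_s$, and hence the cluster.
\end{proof}

\section{Localizing the mirror}\label{sec:loc}

We now prove Theorem \ref{thm:main2}. Throughout this section, $X$ has affine mirror $Y=\Spec R$ over $k$, so that the derived category of all $\cW(X)$-modules is $D(R)$. We write $K$ for the fraction field of $R$. We first state the two results on which the argument depends.

\begin{theorem}[{\cite[\S8.3]{GPS2}, \cite[\S2 and Theorem 1.8]{Sy}}]\label{thm:sylvan}
Let $W\subset X$ be a Liouville subdomain which is itself Weinstein; nothing is assumed about its complement. There is a Viterbo restriction functor $V:\Tw\cW(X)\to\Tw\cW(W)$, which takes a closed Lagrangian brane contained in $W$ to itself. Its image split-generates. Its extension to module categories has a fully faithful right adjoint $V^R$, given by restriction of modules.
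\end{theorem}

\begin{theorem}[{\cite[Theorem 3.3]{Ne}}]\label{thm:neeman}
Let $R$ be a commutative noetherian ring. The kernel of any Bousfield localization of $D(R)$ which preserves direct sums has the form
\[
D_Z(R)=\{C\mid C_\fp=0\text{ for all }\fp\notin Z\},
\]
for a subset $Z\subset\Spec R$ closed under specialization.
\end{theorem}

Restriction of modules preserves direct sums, so Theorem \ref{thm:neeman} applies to $V^RV$.

\begin{notation}\label{not:local}
Let $Z$ be the resulting subset, and let $U=\Spec R\setminus Z$. This set is closed under generization, but we do not yet know that it is open. A complex $C$ is \emph{local} if $\RHom(C',C)=0$ for all $C'\in D_Z(R)$. The functor $V^R$ identifies $\cW(W)$-modules with local complexes. We write $M=V^RV(R)$.
\end{notation}

\begin{lemma}\label{lem:formal}
Let $P$ belong to the thick subcategory generated by $M$, let $C$ be local, and let $\fp\in U$.
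\begin{enumerate}
\item The complex $P$ is bounded below, $P_\fp$ is a perfect $R_\fp$-complex, and $M_\fp\simeq R_\fp$.
\item The complex $\RHom(P,C)$ is local, and is bounded below if $C$ is. Its localization at $\fp$ is $\RHom_{R_\fp}(P_\fp,C_\fp)$.
\item If $H^j(C)=0$ for all $j<i$, then $H^i(C)\to\prod_{\fp\in U}H^i(C)_\fp$ is injective.
\end{enumerate}
\end{lemma}

\begin{proof}
There is an exact triangle $R\Gamma_Z(R)\to R\to M$. The local cohomology complex $R\Gamma_Z(R)$ lies in nonnegative degrees and vanishes at $\fp$. This gives (1) for $P=M$. We have $\RHom(M,C)\simeq\RHom(R,C)=C$, which gives (2) for $P=M$. Both statements are preserved by shifts, cones and summands.

For (3), a nonzero element of the kernel generates a submodule $S\subset H^i(C)$ belonging to $D_Z(R)$. Since $H^i(C)$ is the lowest cohomology of $C$, the inclusion lifts to a nonzero map $S[-i]\to C$. This is impossible because $C$ is local.
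\end{proof}

The next proposition is the heart of the argument.

\begin{proposition}\label{prop:key}
Suppose that $\Tw\cW(W)$ is generated, without taking summands, by a single object $F$. Suppose also that the graded ring $A=HW^*(F,F)$ is nonzero. Put $P=V^R(F)$.
\begin{enumerate}
\item Every invertible homogeneous element of $A$ has degree zero.
\item Assume that $A^i=0$ for $i>0$. Then $A$ is concentrated in degree zero and is an $R$-subalgebra of $K$. For each $\fp\in U$, the complex $P_\fp$ is a shift of $R_\fp$, and $A_\fp=R_\fp$. Every prime of $A$ lies over a point of $U$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Theorem \ref{thm:sylvan}, $P$ lies in the thick subcategory generated by $M$, so Lemma \ref{lem:formal} applies to it. We have $A=H^*\RHom(P,P)$, which makes $A$ an $R$-algebra.

Since $A\neq0$, the set $U$ is nonempty, so it contains the generic point $\eta$. The object $V(G)$ is a twisted complex built from $F$, so $M$ is an iterated cone of shifts of $P$. Taking Euler characteristics over $K$, we see that $\chi(P_\eta)$ divides $\chi(M_\eta)=1$. Thus
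\begin{equation}\label{eq:rank}
\chi(P_\eta)=\pm1.
\end{equation}
In particular $P_\fp\neq0$ for every $\fp\in U$.

For (1), consider the homomorphism of graded rings $A\to\End^*_K(P_\eta)$. Its target is nonzero and lies in finitely many degrees, so it has no invertible homogeneous element of nonzero degree.

For (2), fix $\fp\in U$. Represent $P_\fp$ by a minimal complex of finite free $R_\fp$-modules, with first and last nonzero terms $P^a$ and $P^b$. All differentials vanish modulo $\fp$. Therefore
\[
A^{b-a}_\fp=H^{b-a}\RHom_{R_\fp}(P_\fp,P_\fp)
\]
surjects onto the nonzero module $\Hom(P^a,P^b)\otimes_{R_\fp}R_\fp/\fp R_\fp$. Our hypothesis then forces $a=b$. So $P_\fp$ is a shift of a free module, which has rank one by \eqref{eq:rank}. It follows that $A_\fp=R_\fp$, concentrated in degree zero.

By Lemma \ref{lem:formal}(1) and (2), the complex $\RHom(P,P)$ is local and bounded below. By Lemma \ref{lem:formal}(3), its lowest nonzero cohomology group has nonzero localization at some point of $U$. That group must then be $A^0$. Hence $A=A^0$, and the same lemma shows that $A\to\prod_{\fp\in U}R_\fp$ is injective. Each $R_\fp$ embeds in $K$, compatibly with the maps from $A$, so $A\subset K$.

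Finally, let $\fq\subset A$ be prime. Since $A$ lies in degree zero, $\cW(W)$-modules are complexes of $A$-modules. Let $C$ be the local complex corresponding to $A/\fq$. Then $\RHom(P,C)$ is local, and its only cohomology is the $R$-module $A/\fq$. By Lemma \ref{lem:formal}(3), $(A/\fq)_\fp\neq0$ for some $\fp\in U$. This means that $\fq\cap R\subset\fp$, and so $\fq\cap R\in U$.
\end{proof}

Now let $L\subset X$ be an exact Lagrangian. After adding the differential of a compactly supported function to the Liouville form, a Weinstein neighborhood $W=D^*L$ becomes a Liouville subdomain. A cotangent fiber $F$ generates $\Tw\cW(W)$ without taking summands \cite[Theorem 1.13]{GPS2}. The grading and orientation data which $W$ inherits from $X$ need not be the standard ones, so we must recall how they affect the endomorphisms of $F$.

\begin{notation}
We write $\pi=\pi_1(L)$ and $\mu:\pi\to\ZZ$ for the Maslov class. We write $\Omega_1L\simeq\Omega\tL$ for the identity component of the based loop space.
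\end{notation}

\begin{lemma}\label{lem:fiber}
Suppose that $\operatorname{char}k=2$ or that $\tL$ is spin. Then $A=HW^*(F,F)$ is a $\pi$-graded ring $\bigoplus_{g\in\pi}A(g)$, with
\[
A(1)\cong H_{-*}(\Omega_1L;k).
\]
Each $A(g)$ contains an invertible element $t_g$ of degree $\pm\mu(g)$, so that $A(g)=t_gA(1)$. If $\mu=0$, $L$ is orientable and $\operatorname{char}k\neq2$, then $t_gt_h=c(g,h)\,t_{gh}$ for a $\{\pm1\}$-valued cocycle $c$ whose class pulls back to $w_2(L)$.
\end{lemma}

\begin{proof}
The $\pi$-grading is by homotopy classes of chords. The standard data on $T^*L$ are the grading for which the zero section has vanishing Maslov class, and the background class $w_2(L)$. With these data, $A$ is the Pontryagin ring $H_{-*}(\Omega L;k)$ by \cite{Ab2} and \cite[Corollary 6.1]{GPS3}. We let $t_g$ be the class of a point in the component $g$.

Our data differ from the standard ones by $\mu\in H^1(L;\ZZ)$ and $w_2(L)\in H^2(L;\ZZ/2)$. The second class affects only signs, so it is irrelevant in characteristic two. Otherwise it vanishes on $\tL$. By the exact sequence
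\[
0\to H^2(\pi;\ZZ/2)\to H^2(L;\ZZ/2)\to H^2(\tL;\ZZ/2),
\]
it is then pulled back from a cocycle $c$ on $\pi$.

Changing the data does not change the chords or the holomorphic disks. The degree of a chord in the class $g$ changes by $\pm\mu(g)$. Because both classes come from $\pi$, the contribution of a disk changes by a sign which depends only on the degrees and homotopy classes of its inputs. So each $A(g)$ is merely shifted, and products of homogeneous elements change only by signs. In particular, $t_g$ remains invertible. When $\mu=0$ and $L$ is orientable, the sign for a product of elements of $A(g)$ and $A(h)$ is $c(g,h)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main2}]
By Lemma \ref{lem:fiber} we have $A\neq0$. Applying Proposition \ref{prop:key}(1) to the elements $t_g$ shows that $\mu=0$. Then $A$ lies in nonpositive degrees, so Proposition \ref{prop:key}(2) applies. We conclude that $H_i(\Omega\tL;k)=0$ for $i>0$. The Serre spectral sequence of the path fibration then gives $H_i(\tL;k)=0$ for $i>0$. We also conclude that
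\[
A=\bigoplus_{g\in\pi}k\,t_g
\]
is a commutative domain.

Since $t_gt_h=t_ht_g$ is a nonzero element of both $A(gh)$ and $A(hg)$, the group $\pi$ is abelian. If $g$ has finite order, then a power of $t_g$ is a scalar. As $A$ is a domain and $k$ is algebraically closed, $t_g$ is then itself a scalar, so $g=1$. Thus $\pi\cong\ZZ^d$ for some $d$, and $A$ is a Laurent polynomial ring in $d$ variables.

Because $\tL$ is $k$-acyclic, the classifying map $L\to T^d$ is an isomorphism on homology with coefficients in any $k[\pi]$-module. Constant coefficients give $d\leq N$. The orientation local system of $L$ over $k$ has nonzero homology in degree $N$, which gives $d\geq N$. This local system is trivial, since a nontrivial rank-one local system on a torus is acyclic. If $\operatorname{char}k\neq2$, it follows that $L$ is orientable. In that case the cocycle $c$ is symmetric, because $A$ is commutative. A class in $H^2(\ZZ^N;\ZZ/2)$ is determined by its commutator pairing, so $w_2(L)=0$. This proves (1).

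By Proposition \ref{prop:key}(2), the morphism $\Spec A\to Y$ is a bijection onto $U$ which induces isomorphisms on local rings. Both schemes are of finite type over $k$, so it is an open immersion. We set $T_L=U\cong\Gm^N$. A skyscraper $k_y$ is annihilated by $V$ exactly when $y\in Z$, which is the last sentence of (2).

By (1), $L$ carries a brane structure. Let $Q\in\Perf(Y)$ correspond to $(L,E)$. The degree-zero endomorphisms of $Q$ are $H^0(L;k)=k$, so a maximal ideal of $R$ acts on $Q$ by zero. Hence $Q$ is supported at a single closed point $y$. The object $V(Q)$ is the zero section of $W$ equipped with $E$. It meets $F$ transversely in one point, so $HW^*(F,V(Q))$ is one-dimensional. In particular $V(Q)\neq0$, so $y\in U$.

Now $Q$ is a complex of modules over the local ring at $y$, and so it is local. Since $P_y$ is a shift of that local ring,
\[
HW^*(F,V(Q))=H^*\RHom(P,Q)
\]
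is a shift of $H^*(Q)$. Therefore $Q$ is a shift of $k_y$, and $y\in\Spec A$ is the character by which $A$ acts on $HW^*(F,V(Q))$. Tensoring $E$ with a character $\xi$ of $\pi$ multiplies the action of $t_g$ by $\xi(g)^{\pm1}$. So every point of $T_L$ arises from exactly one $E$. This proves (2).

Finally, suppose $X$ has an affine mirror in every characteristic, and let $L$ be any exact Lagrangian. Applying (1) in characteristic two gives $\pi\cong\ZZ^N$ and $H^2(\tL;\ZZ/2)=0$. Thus $\tL$ is spin, and (1) applies in every characteristic. So $\tL$ is acyclic over every prime field, and hence over $\ZZ$. Being simply connected, it is contractible, and $L$ is homotopy equivalent to $T^N$. A closed manifold homotopy equivalent to a torus is homeomorphic to it. This is classical for $N\leq2$, follows from geometrization for $N=3$, and is proved in \cite{FQ} for $N=4$ and in \cite{KS} for $N\geq5$.
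\end{proof}

\section{SYZ fibers and cluster theory}\label{sec:syz}

In this section, we draw some consequences of Theorem \ref{thm:main2} and indicate its limits. First, exact Lagrangians must intersect one another, just as they do in a cotangent bundle.

\begin{corollary}\label{cor:intersect}
Any two Lagrangians $L,L'\subset X$ satisfying the hypotheses of Theorem \ref{thm:main2} intersect. If they are transverse, they meet in at least $2^N$ points.
\end{corollary}

\begin{proof}
Since $Y$ is irreducible, $T_L$ and $T_{L'}$ have a common point $y$. For the corresponding local systems, the Floer cohomology of $L$ and $L'$ is a shift of $\operatorname{Ext}^*(k_y,k_y)$, which has dimension $2^N$.
\end{proof}

For example, the compact components of the real locus of a smooth real affine variety are disjoint exact Lagrangians. So any real form of $X_{m,n}$ has at most one compact component, and that component is homeomorphic to a torus.

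Next, Sylvan asked whether Viterbo restriction between Weinstein domains is always a localization up to summands \cite[Question 1.7]{Sy}. Hu and Shende \cite{HS2} give sufficient conditions for it to be mirror to a localization of commutative rings, and use them to study freezing. When the mirror is affine, Sylvan's question has a positive answer for every subdomain.

\begin{corollary}
If $X$ has an affine mirror $Y$, then Viterbo restriction to any Weinstein domain $W$ embedded in $X$ as a Liouville subdomain is, up to summands, the quotient of $\Perf(Y)$ by the complexes supported in a specialization-closed subset.
\end{corollary}

\begin{proof}
The kernel $D_Z(R)$ of Notation \ref{not:local} is generated by Koszul complexes, which are perfect. The claim follows by passing to compact objects.
\end{proof}

Affineness cannot be dropped. The cluster variety $\{xx'=1+y^2\}\subset\CC^2\times\CC^\times$ has full rank but not really full rank, and its mirror is a stack. It contains Lagrangian spheres, lying over the arcs which join $y=\sqrt{-1}$ to $y=-\sqrt{-1}$.

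In \cite{G}, the chambers of the SYZ base are interpreted as a higher-dimensional version of the distinction between Clifford and Chekanov tori. Theorem \ref{thm:main} shows that, for the local models and for acyclic cluster varieties, this distinction is complete as far as Floer theory can see. It is also intrinsic: the set of chambers, or of clusters, can be recovered from the symplectic manifold alone.

Two questions remain for cluster varieties. The first is whether Theorem \ref{thm:hms-cluster} holds in every characteristic. If it does, Theorem \ref{thm:main2} removes the spin hypothesis and shows that every exact Lagrangian is homeomorphic to a torus. The second concerns the cases not covered by Theorem \ref{thm:main}(3). There, Floer equivalence classes inject into the open tori of the mirror, and the image contains every cluster chart. We do not know whether an open torus which is not a cluster chart can come from an embedded Lagrangian.

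\begin{thebibliography}{BMRRT}

\bibitem[Ab1]{Ab1} M.~Abouzaid, \emph{Nearby Lagrangians with vanishing Maslov class are homotopy equivalent}, Invent. Math. 189 (2012).

\bibitem[Ab2]{Ab2} M.~Abouzaid, \emph{On the wrapped Fukaya category and based loops}, J. Symplectic Geom. 10 (2012).

\bibitem[AbSm]{AbSm} M.~Abouzaid and I.~Smith, \emph{Exact Lagrangians in plumbings}, Geom. Funct. Anal. 22 (2012).

\bibitem[AS]{AS} M.~Abouzaid and Z.~Sylvan, \emph{Homological mirror symmetry for local SYZ singularities}, arXiv:2107.05068.

\bibitem[Asai]{Asai} S.~Asai, \emph{The wall-chamber structures of the real Grothendieck groups}, Adv. Math. 381 (2021).

\bibitem[BFZ]{BFZ} A.~Berenstein, S.~Fomin and A.~Zelevinsky, \emph{Cluster algebras III: Upper bounds and double Bruhat cells}, Duke Math. J. 126 (2005).

\bibitem[Br]{Br} T.~Bridgeland, \emph{Scattering diagrams, Hall algebras and stability conditions}, Algebr. Geom. 4 (2017).

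\bibitem[BMRRT]{BMRRT} A.~Buan, R.~Marsh, M.~Reineke, I.~Reiten and G.~Todorov, \emph{Tilting theory and cluster combinatorics}, Adv. Math. 204 (2006).

\bibitem[CMMM]{CMMM} M.-W.~Cheung, T.~Magee, T.~Mandel and G.~Muller, \emph{Valuative independence and cluster theta reciprocity}, arXiv:2505.09585.

\bibitem[DR]{DR} G.~Dimitroglou Rizell, \emph{The classification of Lagrangians nearby the Whitney immersion}, Geom. Topol. 23 (2019).

\bibitem[ER]{ER} J.~Engel and M.~Reineke, \emph{Smooth models of quiver moduli}, Math. Z. 262 (2009).

\bibitem[FQ]{FQ} M.~Freedman and F.~Quinn, \emph{Topology of 4-manifolds}, Princeton University Press, 1990.

\bibitem[G]{G} B.~Gammage, \emph{Local mirror symmetry via SYZ}, arXiv:2105.12863.

\bibitem[GPS1]{GPS2} S.~Ganatra, J.~Pardon and V.~Shende, \emph{Sectorial descent for wrapped Fukaya categories}, arXiv:1809.03427.

\bibitem[GPS2]{GPS3} S.~Ganatra, J.~Pardon and V.~Shende, \emph{Microlocal Morse theory of wrapped Fukaya categories}, arXiv:1809.08807.

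\bibitem[GP]{GP} S.~Ganatra and D.~Pomerleano, \emph{A log PSS morphism with applications to Lagrangian embeddings}, J. Topol. 14 (2021).

\bibitem[GHK]{GHK} M.~Gross, P.~Hacking and S.~Keel, \emph{Birational geometry of cluster algebras}, Algebr. Geom. 2 (2015).

\bibitem[GHKK]{GHKK} M.~Gross, P.~Hacking, S.~Keel and M.~Kontsevich, \emph{Canonical bases for cluster algebras}, J. Amer. Math. Soc. 31 (2018).

\bibitem[Hl]{Hl} J.~Hlavinka, \emph{Functorial homological mirror symmetry for acyclic cluster varieties}, arXiv:2611.12751.

\bibitem[HS1]{HS1} M.~Hu and V.~Shende, \emph{Sinks and mirrors}, arXiv:2611.11660.

\bibitem[HS2]{HS2} M.~Hu and V.~Shende, \emph{Ice and mirrors}, arXiv:2611.21484.

\bibitem[KS]{KS} R.~Kirby and L.~Siebenmann, \emph{Foundational essays on topological manifolds, smoothings, and triangulations}, Ann. of Math. Stud. 88, 1977.

\bibitem[Kr]{Kr} T.~Kragh, \emph{Parametrized ring-spectra and the nearby Lagrangian conjecture}, with an appendix by M.~Abouzaid, Geom. Topol. 17 (2013).

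\bibitem[Li]{Li} Y.~Li, \emph{Nonexistence of exact Lagrangian tori in affine conic bundles over $\CC^n$}, arXiv:2104.10050.

\bibitem[Ne]{Ne} A.~Neeman, \emph{The chromatic tower for $D(R)$}, Topology 31 (1992).

\bibitem[Sy]{Sy} Z.~Sylvan, \emph{Orlov and Viterbo functors in partially wrapped Fukaya categories}, arXiv:1908.02317.

\end{thebibliography}

\end{document}
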